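\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,mathrsfs,bbm,enumitem}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\ddr}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\ind}{\mathbbm{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\asp}{$\mathbb{H}$}
\title[Conditioning the critical spatial logistic branching process]{Conditioning the critical spatial logistic branching process on non-extinction in dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
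Logistic continuous-state branching processes, placed at the sites of $\Zd$ and coupled by migration, are studied at their survival threshold. For $d\geq5$ and weak enough competition, the critical population is shown to obey the limit theorems of Kolmogorov and Yaglom, and the tail of its total progeny is equivalent to a multiple of $x^{-1/2}$. Conditioning on a large total progeny, on a large size at a late time or, under Grey's condition, on late extinction leads to one and the same Doob transform. The conditioned population has an infinite lifetime, grows linearly, and differs from the original one by a density-dependent immigration. The migration kernel is symmetric but needs no moment. The branching mechanism only needs a finite mean: competition gives even the mechanisms of infinite variance the critical behavior of Feller's diffusion. No lace expansion is used. The proofs rest on Laplace duality, the sharp Hausdorff--Young inequality and a Liouville theorem for space-time harmonic functions.
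\end{abstract}
\maketitle

\section{Introduction}

A critical branching population with finite variance is alive at time $t$ with a probability of order $1/t$, and on that event its size, divided by $t$, is asymptotically exponential. If it is forced to survive, through its lifetime or through its total progeny, the same immortal population appears in the limit. These results, the first two of which go back to Kolmogorov and Yaglom, come from the independence of distinct families. That independence is lost as soon as individuals compete.

Foucart, Rivero and Winter \cite{FRW} asked how a population with competition can be conditioned on non-extinction, and gave an answer for Lambert's logistic continuous-state branching (LCB) process \cite{L05}. Their conditioned process has a finite lifetime, so it is not an immortal population. An isolated logistic population has no survival threshold comparable to that of a branching process, but one appears when infinitely many such populations exchange migrants. In this article we solve the conditioning problem at that threshold, and recover there the theorems of Kolmogorov and Yaglom, when the dimension is at least five and the competition is weak.

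Let $a$ be a symmetric probability measure on $\Zd$ whose support generates $\Zd$, and set $\mathsf{A}z:=a*z-z$. Let $\theta\in\mathbb{R}$ be a growth rate and
\[
\Psi(x):=\Psi_0(x)-\theta x,\qquad \Psi_0(x):=\frac{\sigma^2}{2}x^2+\int_0^\infty(e^{-xy}-1+xy)\,\pi(\ddr y),
\]
where $\int_0^\infty (y\wedge y^2)\,\pi(\ddr y)<\infty$ and $\Psi_0\not\equiv0$. The \emph{spatial LCB process}, with competition parameter $c>0$, solves
\begin{align}\label{SDE}
Z_t(i)=z(i)&+\int_0^t\Big(\mathsf{A}Z_s(i)+\theta Z_s(i)-\frac c2Z_s(i)^2\Big)\ddr s+\sigma\int_0^t\sqrt{Z_s(i)}\,\ddr B^i_s\\
&+\int_0^t\!\int_0^{Z_{s-}(i)}\!\!\int_0^\infty y\,\bar{\mathcal{M}}^i(\ddr s,\ddr u,\ddr y),\qquad i\in\Zd.\nonumber
\end{align}
Here the $B^i$ are Brownian motions, the $\bar{\mathcal{M}}^i$ are compensated Poisson random measures with intensity $\ddr s\,\ddr u\,\pi(\ddr y)$, and all are independent. The state space is the set $E$ of nonnegative summable functions on $\Zd$, with the norm $|z|:=\sum_i|z(i)|$. The total progeny, the event of survival and the survival threshold are
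\[
J:=\int_0^\infty|Z_s|\,\ddr s,\qquad \mathscr{S}:=\{|Z_t|\underset{t\to\infty}{\longrightarrow}0\}^c,\qquad \theta_c:=\inf\{\theta:\ \P_z(\mathscr{S})>0\text{ for some }z\in E\}.
\]

\subsubsection*{Without competition}
When $c=0$, the total mass is a continuous-state branching (CB) process with mechanism $\Psi$. Then $\theta_c=0$, and $|Z|$ is a martingale at the threshold. Under Grey's condition $\int^\infty\ddr x/\Psi_0(x)<\infty$, conditioning on late extinction gives the Doob transform by this martingale, see Li \cite{Li} and Lambert \cite{L07}. By \cite[Theorem 1]{FRW}, the same law is obtained, with or without Grey's condition, by requiring $J$ to exceed a large exponential variable. The asymptotics depend on the mechanism. For $\Psi_0(x)=x^\alpha$ with $\alpha\in(1,2)$, the survival probability has order $t^{-1/(\alpha-1)}$ and the Yaglom limit is not exponential.

\subsubsection*{With competition, on a single site}
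An LCB process with finite mean and $\Psi(\infty)=\infty$ dies out and has an integrable total progeny, however supercritical its branching may be \cite{F19,FRW}. Its conditioning in \cite{FRW} is the transform by an explicit Bernstein function, which only yields a supermartingale. The conditioning on late extinction belongs here to the theory of quasi-stationary distributions, see Cattiaux et al.\ \cite{C+}, Etheridge et al.\ \cite{EWY}, Li et al.\ \cite{LWZ} and Yamato \cite{Y}. That theory describes populations whose survival probability decays exponentially, as in a subcritical branching process.

\subsubsection*{With competition and migration}
For $\pi=0$, Etheridge \cite{E} proved that the spatial model can persist when the growth rate is large, and Hutzenthaler and Wakolbinger \cite{HW} that it dies out when this rate is small and positive. An analogue on the real line had been studied by Mueller and Tribe \cite{MT}. The threshold is not explicit, and no martingale is at hand to replace $|Z|$. To our knowledge, neither the asymptotics of the survival probability nor the existence of a conditioned process was known at $\theta_c$, in any dimension.

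The closest results concern oriented percolation and the contact process with sufficiently spread-out connections, for $d>4$. Mean-field behavior of the contact process is due to Sakai \cite{Sa} and van der Hofstad and Sakai \cite{HS}. For oriented percolation, the conditioned process (the incipient infinite cluster) and the survival probability were obtained by van der Hofstad, den Hollander and Slade \cite{HHS02,HHS07}. Van der Hofstad and Holmes \cite{HH} derived the Kolmogorov and Yaglom theorems for both models from the convergence of their $r$-point functions. All this relies on the lace expansion, a combinatorial method developed for discrete models, which we shall not use.

\subsubsection*{The role of duality}
Like the LCB process, $Z$ has a Laplace dual $U$, which is a system of diffusions whatever the branching mechanism. It follows that the semigroup of $Z$ maps the functions $1-e^{-\la\cdot,x\ra}$ to mixtures of functions of the same form. Their monotonicity and concavity replace the branching property in three steps.

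First, the mean spatial distribution $m_t$ of the offspring of an infinitesimal mass satisfies $m_{t+s}\leq m_t*m_s$, and the loss of mass in this inequality is bounded by a triangle diagram. A bootstrap then shows that $|m_t|$ stays bounded at the threshold. Bootstraps are standard in high-dimensional critical phenomena \cite{Sl}, and combining one with such a pair of inequalities, in place of an expansion, is an idea of Duminil-Copin and Panis \cite{DP}. Here the bootstrap is closed by a bound on the maximum of a convolution power, in the spirit of Bobkov and Chistyakov \cite{BC}, which needs no information on the shape of $m_t$.

Second, a comparison of one population with the sum of two independent ones shows that the relevant space-time harmonic functions form a space of dimension one. This produces the missing martingale $h(Z_t)$.

Third, the same Liouville theorem gives a law of large numbers for the bracket of $h(Z_t)$, which therefore behaves on large scales like a critical Feller diffusion.

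\section{Main results}

The kernel $a$ and the mechanism $\Psi_0$ are fixed. The constant $c_0=c_0(a,\Psi_0)>0$ below is chosen in Proposition \ref{prop:boot}.

\begin{assumption}[\asp]
\[d\geq5\quad\text{and}\quad 0<c\leq c_0.\]
\end{assumption}

We write $\delta_i$ for the unit mass at $i$. For a function $F$ on $E$, we denote by $\partial_iF$ its derivative in the direction $\delta_i$, and set $\nabla F:=(\partial_iF)_{i\in\Zd}$ and $\Delta_{i,y}F(z):=F(z+y\delta_i)-F(z)$.

\begin{theorem}[The harmonic function]\label{thm1}
Assume \asp. Then $0\leq\theta_c<\infty$. For $\theta=\theta_c$, there are a constant $m_\infty\in[1,2]$ and a translation invariant function $h$ on $E$ with the following properties.
\begin{enumerate}[label=\roman*)]
\item One has $h(0)=0$ and $0<h(z)\leq|z|$ for $z\neq0$. The derivatives $\partial_ih$ are continuous, nonnegative and nonincreasing, and $\partial_ih(0)=1$.
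\item For all $z\in E$, the process $(h(Z_t),t\geq0)$ is a $\P_z$-martingale, and
\[
\E_z\big|\,|Z_t|-m_\infty h(Z_t)\big|\underset{t\to\infty}{\longrightarrow}0.
\]
In particular $\E_z|Z_t|\to m_\infty h(z)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Kolmogorov and Yaglom limits, total progeny]\label{thm2}
Assume \asp\ and $\theta=\theta_c$. There is $V\in(0,\infty)$ such that, with $\mu:=m_\infty V/2$, the following holds for all $z\in E\setminus\{0\}$.
\begin{enumerate}[label=\roman*)]
\item For all $y>0$,
\[
\lim_{t\to\infty}t\,\P_z(|Z_t|>yt)=\frac{2h(z)}{V}\,e^{-y/\mu}.
\]
\item Under Grey's condition,
\[
\lim_{t\to\infty}t\,\P_z(Z_t\neq0)=\frac{2h(z)}{V},
\]
and the law of $|Z_t|/t$ given $\{Z_t\neq0\}$ converges to the exponential law with mean $\mu$.
\item The total progeny is almost surely finite, and
\[
\lim_{x\to\infty}\sqrt{x}\;\P_z(J>x)=\frac{h(z)}{\Gamma(1/2)}\sqrt{\frac{2m_\infty}{V}}.
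\]
\end{enumerate}
\end{theorem}

\begin{remark}
No second moment is assumed. For $\Psi_0(x)=x^\alpha$ with $\alpha\in(1,2)$, an arbitrarily weak competition changes the order of the critical survival probability from $t^{-1/(\alpha-1)}$ to $t^{-1}$, and makes the Yaglom limit exponential. The reason is that a large litter is born at a single site, where most of it is killed before it can disperse, see Lemma \ref{lem:jumps}.
\end{remark}

Let $(\mathcal{F}_s)$ be the canonical filtration on the space of c\`adl\`ag $E$-valued paths. For $z\neq0$, Theorem \ref{thm1} allows us to define a \emph{probability} measure $\P_z^\uparrow$ on this space by
\[
\ddr\P_z^\uparrow=\frac{h(Z_s)}{h(z)}\,\ddr\P_z\quad\text{on }\mathcal{F}_s,\ \text{for all }s\geq0.
\]
Let $\mathbbm{e}$ be a standard exponential variable, independent of $Z$.

\begin{theorem}[The conditioned process]\label{thm3}
Assume \asp\ and $\theta=\theta_c$, and let $z\in E\setminus\{0\}$.
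\begin{enumerate}[label=\roman*)]
\item For every $s\geq0$, the laws
\begin{gather*}
\P_z(\,\cdot\mid J>\mathbbm{e}/q)\ \text{ as }q\to0,\qquad \P_z(\,\cdot\mid J>x)\ \text{ as }x\to\infty,\\
\P_z\big(\,\cdot\ \big|\ |Z_t|>yt\big)\ \text{ as }t\to\infty,\text{ with }y>0\text{ fixed},
\end{gather*}
converge to $\P_z^\uparrow$ in total variation on $\mathcal{F}_s$. Under Grey's condition, so does $\P_z(\,\cdot\mid Z_t\neq0)$ as $t\to\infty$.
\item Under $\P_z^\uparrow$, the variable $|Z_t|/t$ converges in law to the Gamma distribution with shape $2$ and scale $\mu$. In particular $\P_z^\uparrow(\mathscr{S})=1$.
\item Under $\P_z^\uparrow$, the process follows the dynamics \eqref{SDE}, to which are added at each site $i$, when the current state is $w$, a drift and jumps of size $y$ with respective rates
\[
\sigma^2\,\frac{w(i)\,\partial_ih(w)}{h(w)}\qquad\text{and}\qquad\frac{w(i)\,\Delta_{i,y}h(w)}{h(w)}\,\pi(\ddr y).
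\]
\end{enumerate}
\end{theorem}

\begin{remark}
The first conditioning in i) is the one proposed in \cite{FRW}. The immigration in iii) has the same form as the one found there, but the killing term has disappeared. By concavity of $h$, the two rates sum over $i$ to at most $\sigma^2$ and $y\,\pi(\ddr y)$, which are the rates produced by the immortal individual of a CB process.
\end{remark}

We also bound the survival probability above the threshold. When $\int^\infty y^2\pi(\ddr y)<\infty$, both bounds are of order $\theta-\theta_c$.

\begin{proposition}\label{prop:surv}
Assume \asp. If $\theta\leq\theta_c$, then $\P_z(\mathscr{S})=0$ for all $z\in E$. If $\theta=\theta_c+\delta$ with $\delta>0$, and $\varepsilon>0$ satisfies $\Psi_0(\varepsilon)\leq\delta\varepsilon$, then $\P_z(\mathscr{S})\geq1-e^{-\varepsilon h(z)}$. Moreover there is a constant $C$ such that $\P_z(\mathscr{S})\leq C\delta|z|$ for all small $\delta$.
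\end{proposition}

\begin{remark}
The dimension enters through the convergence of a triangle diagram, which behaves like $\int^\infty t^{1-d/2}\ddr t$ for nearest-neighbor migration. For such a migration, other asymptotics are expected when $d\leq4$. The smallness of $c$ plays the part of the spread-out assumption in \cite{Sa,HS,HHS02,HH}. We prove nothing here for $d\leq4$ or for strong competition, and we do not study the spatial shape of the population.
\end{remark}

\noindent\textbf{Organization of the paper.} Section \ref{sec:prelim} contains the duality and the moment bounds. In Section \ref{sec:boot} we introduce a threshold $\theta_*$ through the mean mass, and carry out the bootstrap. The three theorems are proved at $\theta=\theta_*$ in Sections \ref{sec:h}, \ref{sec:KY} and \ref{sec:cond}. The last of these also establishes Proposition \ref{prop:surv} and the equality $\theta_*=\theta_c$.

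\section{Preliminaries}\label{sec:prelim}

For functions on $\Zd$, we write $zx$ for the pointwise product, $\la z,x\ra$ for its sum, $z*x$ for the convolution, and
\[
\tau_iz:=z(i+\cdot),\qquad z^\star(j):=\la z,\tau_jz\ra .
\]
Thus $\la z,k*z\ra=\la z^\star,k\ra$, and $(z*k)^\star=z^\star*k*k$ when $k$ is symmetric. Let $p_t$ be the transition kernel of the random walk with generator $\mathsf{A}$. We set $P_tf(z):=\E_zf(Z_t)$ and $J_t:=\int_0^t|Z_s|\ddr s$.

\subsection{Construction and It\^o's formula}
Equation \eqref{SDE} is solved by standard arguments, see \cite[Section 3]{HW} for the diffusive case and \cite{DL,BLP,BDFK} for the jumps. Its drift $b$ satisfies
\[
\textstyle\sum_i\ind_{\{z(i)>z'(i)\}}\big(b_i(z)-b_i(z')\big)\leq\theta^+|(z-z')^+|.
\]
The Yamada--Watanabe method therefore gives pathwise uniqueness and a comparison principle, and the solution is the increasing limit of the systems restricted to finite boxes. The same holds with an additional drift $-k_t(i)Z_t(i)$, where $k\geq0$ is independent of the noises and bounded on bounded time intervals. This addition can only decrease the solution. The process $Z$ is Markov, and its dynamics are invariant under translations and under $i\mapsto-i$. One has $\E_zZ_t\leq e^{\theta t}z*p_t$, and
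\begin{equation}\label{mass}
|Z_t|-\theta J_t+\frac c2\int_0^t\la Z_s,Z_s\ra\,\ddr s\quad\text{is a martingale.}
\end{equation}
On $\{J<\infty\}$ this martingale converges, since its characteristics are proportional to $J_t$. Hence $|Z_t|$ converges, necessarily to $0$. So, up to a null set,
\begin{equation}\label{SJ}
\mathscr{S}\subset\{J=\infty\}.
\end{equation}

Call a function $F(s,z)$ \emph{smooth} if $F$, $\partial_sF$ and the first and second partial derivatives in $z$ are continuous, the derivatives in $z$ being bounded on bounded time intervals. Apply It\^o's formula to $F(s,Z_s\ind_B)$, with $B$ finite, and let $B\uparrow\Zd$. This gives $\ddr F(s,Z_s)=(\partial_s+\mathscr{L})F(s,Z_s)\ddr s+\ddr N^F_s$, where
\[
\mathscr{L}F(z):=\Big\la\mathsf{A}z+\theta z-\frac c2z^2,\nabla F\Big\ra+\sum_iz(i)\Big[\frac{\sigma^2}{2}\partial_i^2F+\int_0^\infty(\Delta_{i,y}F-y\,\partial_iF)\,\pi(\ddr y)\Big]
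\]
and $N^F$ is the martingale
\[
N^F_t:=\sum_i\sigma\int_0^t\partial_iF(s,Z_s)\sqrt{Z_s(i)}\,\ddr B^i_s+\sum_i\int_0^t\!\int_0^{Z_{s-}(i)}\!\!\int_0^\infty\Delta_{i,y}F(s,Z_{s-})\,\bar{\mathcal{M}}^i(\ddr s,\ddr u,\ddr y).
\]
When $N^F$ and $N^{F'}$ are square integrable, their predictable bracket is the time integral of
\[
\Gamma(F,F')(z):=\sum_iz(i)\Big[\sigma^2\partial_iF\,\partial_iF'+\int_0^\infty\Delta_{i,y}F\,\Delta_{i,y}F'\,\pi(\ddr y)\Big].
\]

For $b\geq0$, one has $\mathscr{L}e^{-b|z|}\geq\Psi(b)|z|e^{-b|z|}$. If $\Psi(b)\geq1$, then $e^{-b|Z_t|-J_t}$ is a submartingale, so that
\begin{equation}\label{CB1}
\E_z[1-e^{-J}]\leq1-e^{-b|z|}.
\end{equation}
Likewise $e^{-u(1-s)|Z_s|}$, $s\leq1$, is a submartingale when $u'=-\Psi(u)$. Under Grey's condition $u(1)$ stays bounded as $u(0)\to\infty$, and therefore
\begin{equation}\label{CB2}
\P_z(Z_1\neq0)\leq1\wedge b|z|\quad\text{for some }b<\infty.
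\end{equation}

\subsection{Laplace duality}
Let $U$ be the continuous $E$-valued process, constructed in the same way, which solves
\[
\ddr U_t(i)=\big(\mathsf{A}U_t(i)-\Psi(U_t(i))\big)\ddr t+\sqrt{cU_t(i)}\,\ddr W^i_t,\qquad U_0=x\in E,
\]
with independent Brownian motions $W^i$. Its total mass has drift at most $\theta|U_t|$ and bracket $c\int|U_t|\ddr t$, so $\sup_{s\leq t}|U_s|$ has moments of all orders. Besides $1-e^{-\la z,x\ra}$, we use its sum over translations,
\[
H(z,x):=\sum_i\big(1-e^{-\la z,\tau_ix\ra}\big)=H(x,z).
\]
Since $\sum_i\la z,\tau_ix\ra=|z||x|$ and $\sum_i\la z,\tau_ix\ra^2=\la z^\star,x^\star\ra$, we have
\begin{equation}\label{Hbounds}
|z||x|-\tfrac12\la z^\star,x^\star\ra\leq H(z,x)\leq|z||x|.
\end{equation}
The next duality is known for $\pi=0$ \cite{HW} and for a single site \cite{F19}.

\begin{lemma}\label{lem:dual}
Let $D(z,x)$ be either $1-e^{-\la z,x\ra}$ or $H(z,x)$, and fix $x\in E$. The function $F_t(z):=\E_xD(z,U_t)$ is smooth, satisfies $\partial_tF_t=\mathscr{L}F_t$, and equals $\E_zD(Z_t,x)$.
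\end{lemma}
\begin{proof}
As a function of $z$,
\[
\mathscr{L}e^{-\la z,x\ra}=e^{-\la z,x\ra}\Big(\la z,\Psi(x)-\mathsf{A}x\ra+\frac c2\la z^2,x\ra\Big).
\]
This is also the drift of $e^{-\la z,U_t\ra}$ when $U_t=x$. Its absolute value, summed over the translates of $x$, is at most $C(|z|+|z|^2)(|x|+|x|^2)$. Taking expectations gives $\partial_tF_t=\mathscr{L}F_t$. The first and second derivatives in $z$ are bounded by $\E_x|U_t|$ and $\E_x|U_t|^2$, and all the required continuity follows by dominated convergence. By It\^o's formula, $F_{t-s}(Z_s)$, $s\leq t$, is a martingale.
\end{proof}

Each function $F=F_t$ of Lemma \ref{lem:dual} vanishes at $0$ and has $\partial_iF\geq0$ and $\partial_i\partial_jF\leq0$. Hence
\begin{equation}\label{concave}
0\leq\partial_iF(z)\leq\partial_iF(0),\quad \la z,\nabla F(z)\ra\leq F(z),\quad 0\leq\Delta_{i,y}F(z)\leq y\,\partial_iF(z)\wedge F(y\delta_i).
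\end{equation}

\begin{lemma}\label{lem:pert}
Let $F_t$ be as in Lemma \ref{lem:dual} and $0\leq u\leq t$.
\begin{enumerate}[label=\roman*)]
\item If $Z$ has growth rate $\theta+\delta$, then $F_{t-u}(Z_u)=F_t(z)+\delta\int_0^u\la Z_s,\nabla F_{t-s}(Z_s)\ra\ddr s+N_u^{F_{t-\cdot}}$.
\item If $Z$ and $Z'$ are independent solutions of \eqref{SDE} started from $z$ and $w$, then
\[
F_t(z+w)=\E F_{t-u}(Z_u+Z'_u)-c\int_0^u\E\big\la Z_sZ'_s,\nabla F_{t-s}(Z_s+Z'_s)\big\ra\,\ddr s.
\]
\item In the setting of ii), there is a process $0\leq Y\leq Z'$ such that $Z_u+Y_u$ has the law at time $u$ of the solution started from $z+w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item i) is It\^o's formula. The generator of the pair $(Z,Z')$, applied to $F(z+w)$, gives $\mathscr{L}F(z+w)+c\la zw,\nabla F(z+w)\ra$, whence ii). For iii), which is the subadditive coupling of \cite{MT}, let $Y$ be driven by the same noises as $Z'$, with the additional drift $-cZ_sY_s$. Then $Y\leq Z'$, the term $c\la zw,\nabla F\ra$ cancels, and $F_{u-s}(Z_s+Y_s)$ is a martingale. This identifies the Laplace functional of $Z_u+Y_u$.
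\end{proof}

By i) and \eqref{concave}, for $\delta\geq0$ the derivative of $s\mapsto\E F_{t-s}(Z_s)$ lies between $0$ and $\delta\,\E F_{t-s}(Z_s)$. Indicating the growth rate by a superscript, we get
\begin{equation}\label{theta}
P^\theta_tf\leq P_t^{\theta+\delta}f\leq e^{\delta t}P_t^\theta f\qquad\text{for }f=1-e^{-\la\cdot,x\ra}.
\end{equation}

\subsection{First and second moments}
By duality, the ratio $(\varepsilon\eta)^{-1}\E_{\varepsilon\delta_0}[1-e^{-\eta Z_t(i)}]$ is nonincreasing in both $\varepsilon$ and $\eta$. Its supremum is
\[
m_t(i):=\lim_{\varepsilon\downarrow0}\uparrow\varepsilon^{-1}\E_{\varepsilon\delta_0}Z_t(i)=\lim_{\eta\downarrow0}\uparrow\eta^{-1}\E_{\eta\delta_0}U_t(i).
\]
The function $m_t$ is symmetric. From $\E_z[1-e^{-\eta Z_t(i)}]\leq\la z,\E_{\eta\delta_i}U_t\ra$, the same bound with $Z$ and $U$ exchanged, and the Markov property, we obtain
\begin{equation}\label{first}
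\E_zZ_t\leq z*m_t,\qquad\E_xU_t\leq x*m_t,\qquad m_{t+s}\leq m_t*m_s,\qquad m_t\leq e^{\theta t}p_t.
\end{equation}
Set $n^y_t:=\E_{y\delta_0}Z_t$, which is also symmetric, and
\[
g_t:=\sigma^2\,m_t*m_t+\int_0^\infty n_t^y*n_t^y\,\pi(\ddr y).
\]

\begin{lemma}\label{lem:second}
For all $z,x\in E$ and $t\geq0$, pointwise on $\Zd$,
\begin{align*}
\E_zZ_t^\star&\leq(\E_zZ_t)^\star+\int_0^t\E_z|Z_{t-s}|\;g_s\,\ddr s,\\
\E_xU_t^\star&\leq x^\star*m_t*m_t+c\int_0^t\E_x|U_{t-s}|\;m_s*m_s\,\ddr s.
\end{align*}
\end{lemma}
\begin{proof}
Let $f_i(z):=(1-e^{-\eta z(i)})/\eta$. The bracket of the bounded martingales $P_{t-s}f_i(Z_s)$ gives
\[
\mathrm{Cov}_z\big(f_i(Z_t),f_j(Z_t)\big)=\int_0^t\E_z\Gamma(P_sf_i,P_sf_j)(Z_{t-s})\,\ddr s.
\]
By \eqref{concave}, $0\leq\partial_kP_sf_i\leq m_s(i-k)$ and $0\leq\Delta_{k,y}P_sf_i\leq n_s^y(i-k)$. Insert these bounds, let $\eta\downarrow0$, and sum over the pairs $(i,j)$ with a given difference. This is the first inequality.

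For the second, use Lemma \ref{lem:pert}-ii) with $D=H$, $u=t$, $z=\varepsilon\delta_0$ and $w=\varepsilon\delta_j$. One has
\[
H(z,x)+H(w,x)-H(z+w,x)=\sum_i(1-e^{-\la z,\tau_ix\ra})(1-e^{-\la w,\tau_ix\ra})\leq\la z,x^\star*w\ra
\]
for all $z,w,x$, and $\partial_kF_s\leq\E_x|U_s|$. By independence and \eqref{first},
\[
\frac{F_t(z)+F_t(w)-F_t(z+w)}{\varepsilon^2}\leq(x^\star*m_t*m_t)(j)+c\int_0^t\E_x|U_{t-s}|\,(m_s*m_s)(j)\,\ddr s.
\]
The left-hand side increases to $\E_xU_t^\star(j)$ as $\varepsilon\downarrow0$.
\end{proof}

\section{The mean mass at the threshold}\label{sec:boot}

In this section $d\geq5$, and constants depend only on $a$. Define
\[
\theta_*:=\sup\{\theta:\ |m_t|<1\text{ for some }t>0\}\in[0,\infty],\qquad S(\theta):=\sup_{t\geq0}|m_t|\geq1.
\]
By \eqref{theta}, $m_t^\theta\leq m_t^{\theta+\delta}\leq e^{\delta t}m_t^\theta$, and by \eqref{first}, $|m_t|$ is submultiplicative. So $|m_t|$ decays exponentially for $\theta<\theta_*$, locally uniformly in $\theta$, and $S$ is continuous on $(-\infty,\theta_*)$. If $\theta_*<\infty$, then $|m_t|\geq1$ for all $t$ at $\theta=\theta_*$.

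The effective variance of the branching will be controlled by
\[
\Sigma:=\sigma^2+\int_0^\infty\Big(y^2\wedge\frac yc\Big)\pi(\ddr y).
\]
By dominated convergence, $c\Sigma\to0$ as $c\to0$.

\begin{lemma}\label{lem:jumps}
For $\theta\in[0,1]$,
\[
\int_0^1|n_s^y|^2\ddr s\leq C\Big(y^2\wedge\frac yc\Big),\qquad\int_0^1|g_s|\,\ddr s\leq C\Sigma,\qquad|m_1|\geq1+\theta-Cc\Sigma.
\]
\end{lemma}
\begin{proof}
For $s\leq1$ we have $|n_s^y|\leq ey$. By \eqref{mass} and Jensen's inequality, $\int_0^1n_s^y(0)^2\ddr s\leq Cy/c$. The mean mass outside the origin, $r(s):=|n_s^y|-n_s^y(0)$, satisfies $r(0)=0$ and $r'(s)\leq r(s)+n_s^y(0)$. Hence $r(s)\leq e\int_0^1n_u^y(0)\ddr u\leq C\sqrt{y/c}$. The first two bounds follow.

Lemma \ref{lem:second} now gives $\E_{\varepsilon\delta_0}\la Z_s,Z_s\ra\leq e^2\varepsilon^2+C\varepsilon\Sigma$ for $s\leq1$. By \eqref{mass},
\[
\E_{\varepsilon\delta_0}|Z_1|\geq e^\theta\varepsilon-Cc(\varepsilon^2+\varepsilon\Sigma).
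\]
Divide by $\varepsilon$ and let $\varepsilon\to0$.
\end{proof}

Set
\[
G:=\int_0^\infty m_s*m_s\,\ddr s,\qquad\tG:=\int_0^\infty g_s\,\ddr s.
\]
Their scalar product is the triangle diagram of the model.

\begin{lemma}\label{lem:heat}
There is an integer $K\geq4$, depending only on $a$, such that if $\theta\in[0,1/K]$ and $S(\theta)\leq1+1/K$, then for all $t\geq0$,
\begin{gather}
\|m_t\|_\infty\leq C(1+t)^{-9/4},\qquad\int_0^t|g_s|\ddr s\leq C\Sigma(1+t),\label{heat}\\
\|m_t*m_t*G\|_\infty\leq C(1+t)^{-5/4},\qquad\|m_t*m_t*\tG\|_\infty\leq C\Sigma(1+t)^{-5/4}.\label{tri}
\end{gather}
In particular $G$ and $\tG$ are bounded, $G$ vanishes at infinity, and $\la G,\tG\ra\leq C\Sigma$.
\end{lemma}
\begin{proof}
We normalize the Fourier transform with the kernel $\exp(-2\mathrm{i}\,\pi k\cdot x)$, where for once $\pi$ is the number. Beckner's sharp Hausdorff--Young inequality \cite{Be} states that $\|\hat f\|_{K}\leq(p^{1/p}K^{-1/K})^{d/2}\|f\|_p$ for functions on $\mathbb{R}^d$, where $K\geq2$ and $1/p+1/K=1$. Since $p^{K-1}\leq e$ and $\|f\|_p^K\leq\|f\|_1^{K-1}\|f\|_\infty$, it gives
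\begin{equation}\label{HY}
\int_{\mathbb{R}^d}|\hat f|^K\leq(e/K)^{d/2}\,\|f\|_1^{K-1}\|f\|_\infty.
\end{equation}
As the support of $a$ generates $\Zd$, there is a Gaussian density $\phi$ on $\mathbb{R}^d$ such that $0<\hat p_1\leq\hat\phi$ on $[-\frac12,\frac12]^d$. Fix $s\geq0$ and put $f:=\sum_im_s(i)\phi(\cdot-i)$. Then $\|f\|_1\leq1+1/K$ and $\|f\|_\infty\leq C\|m_s\|_\infty$. By \eqref{first}, $m_{K(s+1)}\leq e\,(m_s*p_1)^{*K}$. Fourier inversion and \eqref{HY} yield
\[
\|m_{K(s+1)}\|_\infty\leq e\int_{[-\frac12,\frac12]^d}|\hat m_s\hat p_1|^K\leq e\int_{\mathbb{R}^d}|\hat f|^K\leq C_1K^{-d/2}\|m_s\|_\infty,
\]
where $C_1$ does not depend on $K$. Since $d\geq5$, we can fix $K\geq4$ with $C_1K^{-d/2}\leq K^{-9/4}$. Iterating from $s=0$, we get $\|m_{t_n}\|_\infty\leq K^{-9n/4}$ at $t_n:=K+\dots+K^n\leq2K^n$. For $t\geq t_n$ we have $\|m_t\|_\infty\leq2\|m_{t_n}\|_\infty$. This proves the first bound in \eqref{heat}.

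For $u\geq1$ and $v\in[0,1]$, one has $n^y_u\leq n^y_v*m_{u-v}$. Averaging over $v$ and using Lemma \ref{lem:jumps}, we find
\[
|g_u|\leq C\Sigma\quad\text{and}\quad\|g_u\|_\infty\leq C\Sigma u^{-9/4}\qquad\text{for }u\geq1.
\]
Together with $\int_0^1|g_u|\ddr u\leq C\Sigma$, this completes \eqref{heat}. Next,
\[
\|m_t*m_t*g_u\|_\infty\leq\min\big(2\|m_t\|_\infty|g_u|,\ 4\|g_u\|_\infty\big),
\]
and integration over $u$ gives the second bound in \eqref{tri}. The first is obtained in the same way. Finally $\la G,\tG\ra=\int_0^\infty(m_t*m_t*\tG)(0)\ddr t$, and $G$ is the uniform limit of the summable functions $\int_0^Tm_s*m_s\ddr s$.
\end{proof}

\begin{proposition}\label{prop:boot}
There is $c_0>0$, depending on $a$ and $\Psi_0$, such that for $c\leq c_0$ one has $\theta_*<\lim_{x\to\infty}\Psi_0(x)/x$ and, at $\theta=\theta_*$, the conclusions of Lemma \ref{lem:heat} hold, together with
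\begin{equation}\label{crit}
1\leq|m_t|\leq2\quad\text{for all }t\geq0,\qquad c\,\la G,\tG\ra\leq\tfrac18.
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $\theta\in[0,1/K]$ and $S(\theta)\leq1+1/K$. Lemma \ref{lem:second} and \eqref{first} give
\begin{equation}\label{second}
\E_zZ_t^\star\leq z^\star*m_t*m_t+2|z|\tG,\qquad\E_xU_t^\star\leq x^\star*m_t*m_t+2c|x|G.
\end{equation}
Let $Z$ and $U$ be independent and both start from $\varepsilon\delta_0$. By the Markov property, duality and \eqref{Hbounds},
\[
\varepsilon^2|m_{2t}|\geq\E H(Z_{2t},\varepsilon\delta_0)=\E H(Z_t,U_t)\geq\E|Z_t|\,\E|U_t|-\tfrac12\la\E Z_t^\star,\E U_t^\star\ra.
\]
Insert \eqref{second}, divide by $\varepsilon^2$ and let $\varepsilon\to0$. We obtain $|m_{2t}|\geq|m_t|^2-\beta$, where $\beta:=C_2c\Sigma$ is the upper bound for $2c\la G,\tG\ra$ given by Lemma \ref{lem:heat}. Hence $S\geq S^2-\beta$, and since $S\geq1$,
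\[
S(\theta)\leq1+\beta.
\]
By the last bound of Lemma \ref{lem:jumps}, this also forces $\theta\leq C_3c\Sigma$.

Choose $c_0$ so that, for $c\leq c_0$, both $\beta$ and $C_3c\Sigma$ are smaller than $1/K$ and than $\lim\Psi_0(x)/x>0$. On $I:=[0,1/K]\cap[0,\theta_*)$ the function $S$ is continuous and avoids $(1+\beta,1+1/K]$, and $S(0)=1$. So $S\leq1+\beta$ on $I$, and $I\subset[0,C_3c\Sigma]$. Therefore $\theta_*\leq C_3c\Sigma$. Each $|m_t|$ is continuous in $\theta$, so $S(\theta_*)\leq1+\beta$; this is also true if $\theta_*=0$. Thus Lemma \ref{lem:heat} applies at $\theta_*$, and $2c\la G,\tG\ra\leq\beta\leq1/4$.
\end{proof}

From now on we assume \asp\ and, unless otherwise stated, $\theta=\theta_*$. Constants may depend on all the parameters. We record that \eqref{second} holds, and that summing the first bound of Lemma \ref{lem:second} over $\Zd$ gives
\begin{equation}\label{var}
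\E_z|Z_t|\leq2|z|,\qquad\mathrm{Var}_z|Z_t|\leq C(1+t)|z|.
\end{equation}

\section{The harmonic function}\label{sec:h}

\subsection{A Liouville theorem}
Fix $x\in E$ and let $F_t:=P_tH(\cdot,x)=\E_xH(\cdot,U_t)$. This function is translation invariant. By \eqref{second},
\begin{equation}\label{deriv}
\begin{gathered}
0\leq\partial_iF_t\leq\partial_iF_t(0)=\E_x|U_t|\leq2|x|,\\
0\leq-\partial_i\partial_jF_t\leq\E_xU_t^\star(i-j)\leq\big(x^\star*m_t*m_t+2c|x|G\big)(i-j).
\end{gathered}
\end{equation}
The $F_t$ are thus uniformly Lipschitz on the separable space $E$. Any sequence of times tending to infinity has a subsequence $(t_n)$ along which $F_{t_n-N}$ converges pointwise for every integer $N\geq0$. Then $F_{t_n-s}=P_{N-s}F_{t_n-N}$ converges to some $F^s$ for every $s\geq0$. The partial derivatives converge as well, because the second derivatives are uniformly bounded.

Let $\mathscr{E}$ be the linear span of all the families $(F^s)_{s\geq0}$ obtained in this way, for all $x$. It is stable under time shifts. By dominated convergence, \eqref{deriv} and \eqref{heat}, every $F\in\mathscr{E}$ satisfies $F^s(0)=0$ and
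\begin{equation}\label{classE}
F^s=P_uF^{s+u},\qquad|\partial_iF^s|\leq C,\qquad|\partial_iF^s(z+w)-\partial_iF^s(z)|\leq C\,(G*w)(i)
\end{equation}
for $z,w\in E$. It also satisfies the identity of Lemma \ref{lem:pert}-ii), with $F_{t-r}$ replaced by $F^{s+r}$ for $0\leq r\leq u$. Write
\[
\alpha(s):=\partial_0F^s(0),\qquad M:=\sup_{s,z,i}|\partial_iF^s(z)|<\infty.
\]

\begin{lemma}\label{lem:liouville}
Every $F\in\mathscr{E}$ satisfies
\begin{equation}\label{R1}
|\partial_iF^s(z)-\alpha(s)|\leq cM\,(G*z)(i).
\end{equation}
If moreover $\alpha(0)=0$, then $F=0$.
\end{lemma}
\begin{proof}
Let $Z$ and $Z'$ be independent and start from $z$ and $w$. By Lemma \ref{lem:pert}-ii),
\begin{align*}
F^s(z+w)-F^s(z)-F^s(w)={}&\E\big[F^{s+u}(Z_u+Z'_u)-F^{s+u}(Z_u)-F^{s+u}(Z'_u)\big]\\
&-c\int_0^u\E\big\la Z_rZ'_r,\nabla F^{s+r}(Z_r+Z'_r)\big\ra\ddr r.
\end{align*}
By \eqref{classE}, the first term is at most $C\,\E\la Z_u,G*Z'_u\ra\leq C|z||w|\,\|m_u*m_u*G\|_\infty$ in absolute value. It vanishes as $u\to\infty$, by \eqref{tri}. The second is at most
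\[
cM\int_0^\infty\la z*m_r,w*m_r\ra\ddr r=cM\la G*z,w\ra.
\]
Taking $w=\varepsilon\delta_i$ and $\varepsilon\to0$ gives \eqref{R1}.

We next compare $\alpha$ at different times. By \eqref{R1}, $|F^u(w)-\alpha(u)|w||\leq\frac12cM\la w^\star,G\ra$. Insert this in $F^0(\varepsilon\delta_0)=\E_{\varepsilon\delta_0}F^u(Z_u)$, divide by $\varepsilon$ and let $\varepsilon\to0$. By \eqref{second} and \eqref{crit},
\[
\big|\alpha(0)-\alpha(u)|m_u|\big|\leq cM\la G,\tG\ra\leq M/8.
\]
If $\alpha(0)=0$, then $|\alpha(u)|\leq M/8$ for all $u$, since $|m_u|\geq1$.

The bound \eqref{R1} is of no use for large $z$, so we let the initial population disperse first. Take the coupling of Lemma \ref{lem:pert}-iii) with $w=\varepsilon\delta_i$. By \eqref{R1} and $Y\leq Z'$,
\begin{align*}
|F^s(z+\varepsilon\delta_i)-F^s(z)|&\leq\E\big|F^{s+u}(Z_u+Y_u)-F^{s+u}(Z_u)\big|\\
&\leq\frac M8\,\E|Z'_u|+cM\,\E\la Z'_u,G*Z_u\ra+cM\,\E\la(Z'_u)^\star,G\ra.
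\end{align*}
Divide by $\varepsilon$ and let $\varepsilon\to0$. As $Z$ and $Z'$ are independent,
\[
|\partial_iF^s(z)|\leq\frac M4+cM|z|\,\|m_u*m_u*G\|_\infty+2cM\la G,\tG\ra.
\]
Letting $u\to\infty$, we get $M\leq M/4+M/4$. Hence $M=0$.
\end{proof}

So $\mathscr{E}$ has dimension at most one. To find a nonzero element, take $x=\eta\delta_0$. By \eqref{Hbounds}, duality and \eqref{second},
\[
2\eta\geq\E_x|U_t|\geq\limsup_{\varepsilon\to0}\varepsilon^{-1}\E_{\varepsilon\delta_0}H(Z_t,x)\geq\eta|m_t|-\eta^2\tG(0)\geq\eta/2
\]
for all $t$, if $\eta$ is small. A corresponding limit family $F$ has $\alpha(s)\in[\eta/2,2\eta]$ for all $s$. Its time shift by $u$ is a multiple $k(u)F$ of $F$, and $k(u)^n=\alpha(nu)/\alpha(0)$ stays in $[1/4,4]$. Hence $k(u)=1$, and $F^s$ does not depend on $s$. We define
\[
h:=F^0/\alpha(0).
\]
Then $P_th=h$ and $\partial_ih(0)=1$. The function $h$ inherits \eqref{concave}, and its derivatives are continuous and nonincreasing. By \eqref{R1},
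\begin{equation}\label{hbounds}
1-c\,(G*z)(i)\leq\partial_ih(z)\leq1,\qquad\text{hence}\qquad C^{-1}(1\wedge|z|)\leq h(z)\leq|z|.
\end{equation}
This proves Theorem \ref{thm1}-i) and the martingale property. We can also pass to the limit in Lemma \ref{lem:pert}-i), by dominated convergence for stochastic integrals. When $Z$ has growth rate $\theta_*+\delta$, this gives
\begin{equation}\label{itoh}
h(Z_t)=h(z)+\delta\int_0^t\la Z_s,\nabla h(Z_s)\ra\ddr s+N^h_t.
\end{equation}

\subsection{Averaging}
Fix $R>0$. For a function $\varphi$ on $E$, define the seminorm
\[
\|\varphi\|_*:=\sup_{0<|z|\leq R}\ \sup_{u\geq0}\ |z|^{-1}\E_z|\varphi(Z_u)|.
\]
Then $\|P_t\varphi\|_*\leq\|\varphi\|_*$ and $\|h\|_*=1$. Call $\psi:E\to\mathbb{R}$ \emph{quasi-local} if it is bounded and uniformly continuous for the pseudo-distance $\sum_j|w(j)-w'(j)|G(j)$.

\begin{proposition}\label{prop:avg}
Let $\psi$ be quasi-local and $\varphi(z):=\sum_iz(i)\psi(\tau_iz)$. There is a constant $\kappa(\varphi)$, independent of $R$, such that $\|P_t\varphi-\kappa(\varphi)h\|_*\to0$ as $t\to\infty$.
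\end{proposition}
\begin{proof}
Consider the population seen from a typical individual, that is, the measures
\[
\Pi^z_u:=|z|^{-1}\E_z\sum_iZ_u(i)\,\delta_{\tau_iZ_u}
\]
on $E$. Their mass is at most $2$. By \eqref{second}, their intensity $I:=\int w\,\Pi_u^z(\ddr w)$ satisfies
\begin{equation}\label{intens}
I\leq|z|^{-1}z^\star*m_u*m_u+2\tG.
\end{equation}
By Lemma \ref{lem:heat}, the following holds uniformly in $u\geq0$ and $0<|z|\leq R$, with $B$ ranging over finite sets:
\begin{equation}\label{tight}
\|I\|_\infty\leq C,\qquad\lim_{B\uparrow\Zd}\la I,G\ind_{B^c}\ra=0,\qquad\lim_{t\to\infty}\la I,x^\star*m_t*m_t\ra=0.
\end{equation}

We first prove the conclusion for the function $H(\cdot,x)$ in place of $\varphi$. Put $\alpha_t:=\E_x|U_t|$ and $D_t:=P_tH(\cdot,x)-\alpha_th$. Every element of $\mathscr{E}$ is a multiple of $h$, so $\partial_0D_t\to0$ pointwise. By equicontinuity, the convergence is uniform on compact sets. Translation invariance gives $D_t(w)=\sum_iw(i)\int_0^1\partial_0D_t(v\tau_iw)\ddr v$, whence
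\[
|z|^{-1}\E_z|D_t(Z_u)|\leq\int\Pi_u^z(\ddr w)\int_0^1|\partial_0D_t(vw)|\,\ddr v.
\]
By \eqref{deriv} and \eqref{classE},
\[
|\partial_0D_t(vw)|\leq|\partial_0D_t(vw\ind_B)|+\la w,x^\star*m_t*m_t\ra+C\la w,G\ind_{B^c}\ra.
\]
For fixed $B$, the first term is bounded and tends to $0$ uniformly on $\{\max_Bw\leq L\}$, while $\Pi^z_u(\max_Bw>L)\leq C_B/L$. The other two terms are controlled by \eqref{tight}. Letting $t\to\infty$, then $L\to\infty$, then $B\uparrow\Zd$, we get $\|D_t\|_*\to0$. Finally $(\alpha_t-\alpha_{t+s})h=D_{t+s}-P_sD_t$, so
\[
|\alpha_t-\alpha_{t+s}|\leq\|D_{t+s}\|_*+\|D_t\|_*.
\]
Hence $\alpha_t$ converges, and the conclusion holds for $H(\cdot,x)$.

The functions that satisfy the conclusion form a linear space. It is closed for $\|\cdot\|_*$, because $P_t$ is a contraction and $|\kappa(\varphi)|\leq\|\varphi\|_*$. It remains to approximate $\varphi$. Changing $\psi$ into $\psi'$ changes $\varphi$ by at most $\sup_{u,z}\Pi_u^z(|\psi-\psi'|)$ in seminorm. By \eqref{tight}, we may thus replace $\psi(w)$ by $\psi((w\wedge L)\ind_B)$, with $B$ and then $L$ large. This is a continuous function on $[0,\infty]^B$. By the Stone--Weierstrass theorem, we may replace it by a linear combination of functions $e^{-\la w,x\ra}$. Last, multiplying by $(1-e^{-\varepsilon w(0)})/(\varepsilon w(0))$ costs at most $C\varepsilon\,I(0)$. The resulting function $\varphi$ is a linear combination of the functions
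\[
\sum_i\big(1-e^{-\varepsilon z(i)}\big)e^{-\la\tau_iz,x\ra}=H(z,x+\varepsilon\delta_0)-H(z,x).
\]
The constant does not depend on $R$, since $\kappa(\varphi)h(z)=\lim_t\E_z\varphi(Z_t)$.
\end{proof}

We apply this to two functions. The choice $\psi=1$ defines $m_\infty:=\kappa(|\cdot|)$. Letting $z\to0$ shows that $m_\infty=\lim_t|m_t|\in[1,2]$. The second function is $\Gamma(h,h)$, which corresponds to
\[
\psi_h(w):=\sigma^2\big(\partial_0h(w)\big)^2+\int_0^\infty\big(\Delta_{0,y}h(w)\big)^2\pi(\ddr y).
\]

\begin{lemma}\label{lem:V}
One has $\int_0^\infty h(y\delta_0)^2\pi(\ddr y)<\infty$, the function $\psi_h$ is quasi-local, and $V:=\kappa(\Gamma(h,h))$ is positive.
\end{lemma}
\begin{proof}
Since $h(y\delta_0)=P_sh(y\delta_0)\leq|n_s^y|$ for all $s$, the integral is finite by Lemma \ref{lem:jumps}. We have $0\leq\Delta_{0,y}h\leq h(y\delta_0)$, and $\partial_0h$ and $y^{-1}\Delta_{0,y}h$ are Lipschitz for the pseudo-distance, by \eqref{classE}. So $\psi_h$ is quasi-local by dominated convergence.

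On the set $\{c\la w,G\ra\leq1/2\}$, \eqref{hbounds} gives $\partial_0h(w+y\delta_0)\geq1/2-cG(0)y$. Since $\Psi_0\not\equiv0$, the function $\psi_h$ is bounded below there by a positive constant. By \eqref{intens}, \eqref{tri} and \eqref{crit}, the complement of this set has $\Pi_t^z$-measure at most $2c\la I,G\ra\leq1/2+o(1)$ as $t\to\infty$. The total mass of $\Pi^z_t$ is at least $h(z)/|z|$, which exceeds $3/4$ for small $z$. For such $z$, we conclude that $Vh(z)=|z|\lim_t\Pi_t^z(\psi_h)>0$.
\end{proof}

In particular $\Gamma(h,h)(z)\leq C|z|$, and \eqref{itoh} gives
\begin{equation}\label{varh}
\E_z\big(h(Z_{t+T})-h(Z_t)\big)^2\leq CT|z|.
\end{equation}

\section{End of the proof of Theorem \ref{thm1} and proof of Theorem \ref{thm2}}\label{sec:KY}

In this section, $o(|z|)$ denotes a quantity whose ratio to $|z|$ tends to $0$, as $n$ or $t$ tends to infinity, uniformly in $0<|z|\leq R$ for every $R$. The parameter $n$ is real.

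\begin{lemma}\label{lem:riccati}
Let $q\geq0$ and $L>0$, and let $v:[0,L]\to[0,\infty)$ solve $v'=\frac V2v^2-qm_\infty$. Then
\[
n\,\E_z\Big[1-\exp\Big(-\frac{v(L)}{n}h(Z_{Ln})-\frac{q}{n^2}J_{Ln}\Big)\Big]=v(0)h(z)+o(|z|).
\]
\end{lemma}
\begin{proof}
For $s\leq Ln$, put $v_s:=v(s/n)$ and $X_s:=\exp(-v_sh(Z_s)/n-qJ_s/n^2)\in(0,1]$. Since $n(1-X_0)=v(0)h(z)+o(|z|)$, we must show that $n\,\E_z[X_{Ln}-X_0]=o(|z|)$.

We apply It\^o's formula, using \eqref{itoh}, and expand the jump term by means of
\[
|e^{-r}-1+r-r^2/2|\leq r^2(1\wedge r),\qquad r\geq0.
\]
By the equation for $v$, the drift of $X$ is
\[
\frac{X_s}{n^2}\Big[\frac{v_s^2}{2}\big(\Gamma(h,h)-Vh\big)(Z_s)-q\big(|Z_s|-m_\infty h(Z_s)\big)+\rho_s\Big],
\]
where
\[
|\rho_s|\leq C|Z_s|\int_0^\infty h(y\delta_0)^2\Big(1\wedge\frac{h(y\delta_0)}{n}\Big)\pi(\ddr y).
\]
The integral tends to $0$ by Lemma \ref{lem:V}, so $\rho$ contributes $o(|z|)$. It remains to prove that
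\begin{equation}\label{BG}
\frac1n\int_0^{Ln}\big|\E_z[X_s\bar\varphi(Z_s)]\big|\,\ddr s=o(|z|)
\end{equation}
for $\bar\varphi=\Gamma(h,h)-Vh$ and for $\bar\varphi=|\cdot|-m_\infty h$. In both cases $|\bar\varphi(w)|\leq C|w|$, and $\|P_T\bar\varphi\|_*\to0$ as $T\to\infty$ by Proposition \ref{prop:avg}.

Fix $T$. The times $s\leq T$ contribute $o(|z|)$. For $s\geq T$, the Markov property and the Cauchy--Schwarz inequality give
\[
\big|\E_z[X_s\bar\varphi(Z_s)]\big|\leq|z|\,\|P_T\bar\varphi\|_*+C\big(\E_z(X_s-X_{s-T})^2\big)^{1/2}\big(\E_z|Z_s|^2\big)^{1/2}.
\]
By \eqref{var}, $\E_z|Z_r|^2\leq Cn|z|$ for $r\leq Ln$. With \eqref{varh} and $|v_s-v_{s-T}|\leq CT/n$, this gives $\E_z(X_s-X_{s-T})^2\leq C_T|z|n^{-2}$. The last term above is thus at most $C_T|z|n^{-1/2}$. Letting $n\to\infty$ and then $T\to\infty$ proves \eqref{BG}.
\end{proof}

With $q=0$, $L=1$ and $v(1)=\lambda>0$, the lemma reads
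\begin{equation}\label{laph}
t\,\E_z\big[1-e^{-\lambda h(Z_t)/t}\big]=\frac{\lambda}{1+\lambda V/2}\,h(z)+o(|z|).
\end{equation}
The next lemma completes the proof of Theorem \ref{thm1} at $\theta_*$.

\begin{lemma}\label{lem:LLN}
One has $\E_z[1\wedge|Z_t|]=o(|z|)$ and $\E_z\big||Z_t|-m_\infty h(Z_t)\big|=o(|z|)$. For all $\lambda>0$,
\begin{equation}\label{lapZ}
t\,\E_z\big[1-e^{-\lambda|Z_t|/t}\big]=\frac{2h(z)}{V}\,\frac{\lambda\mu}{1+\lambda\mu}+o(|z|).
\end{equation}
\end{lemma}
\begin{proof}
For $t\geq\lambda$ and $r\geq0$, we have $1\wedge r\leq(2t/\lambda)(1-e^{-\lambda r/t})$. So \eqref{laph} gives
\[
\E_z[1\wedge h(Z_t)]\leq\frac{4|z|}{\lambda V}+o(|z|).
\]
As $\lambda$ is arbitrary, the first claim follows from \eqref{hbounds}.

Let $\bar\varphi:=|\cdot|-m_\infty h$. By \eqref{var} and \eqref{varh}, for any $T,\eta>0$,
\[
\E_w|\bar\varphi(Z_T)-P_T\bar\varphi(w)|\leq\min\big(C|w|,\sqrt{C_T|w|}\big)\leq\eta|w|+C_{T,\eta}(1\wedge|w|).
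\]
By the Markov property and the first claim,
\[
\E_z|\bar\varphi(Z_t)|\leq|z|\,\|P_T\bar\varphi\|_*+2\eta|z|+o(|z|).
\]
Taking $T$ large and $\eta$ small proves the second claim. It allows us to replace $m_\infty h(Z_t)$ by $|Z_t|$ in \eqref{laph}, written for the parameter $\lambda m_\infty$. This is \eqref{lapZ}.
\end{proof}

We still have to exclude survival with a mass much smaller than $t$. The following induction over doubling times is similar to the one in \cite{HH}.

\begin{lemma}\label{lem:apriori}
For every $b>0$ there is $C_b$ such that $\E_z[1\wedge b|Z_t|]\leq C_b|z|/t$ for all $z\in E$ and $t>0$.
\end{lemma}
\begin{proof}
Let $\Phi_t(b):=\sup_{z\neq0}|z|^{-1}\E_z[1\wedge b|Z_t|]\leq2b$. The expectation is subadditive in $z$, by Lemma \ref{lem:pert}-iii), so the supremum may be restricted to $|z|\leq1$. The function $\Phi_t$ is nondecreasing, and the Markov property gives
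\[
\Phi_{t+s}(b)\leq\Phi_t(\Phi_s(b)).
\]
Put $L:=16/V$. Since $1\wedge r\leq2(1-e^{-r})$, \eqref{lapZ} gives $\limsup_tt\,\Phi_t(L/t)\leq4/V$. There is thus $t_0$ such that $\Phi_t(L/t)\leq L/(2t)$ for all $t\geq t_0$. By Lemma \ref{lem:LLN}, $\Phi_{s_0}(b)\leq L/t_0$ for some $s_0$. By induction,
\[
\Phi_{s_0+(2^k-1)t_0}(b)\leq\frac{L}{2^kt_0},\qquad k\geq0.
\]
Intermediate times are covered by $\Phi_{t+s}(b)\leq2\Phi_s(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
i) Consider the finite measures $(1-e^{-y})\,t\,\P_z(|Z_t|/t\in\ddr y)$ on $[0,\infty)$. The Laplace transform of such a measure at $\lambda\geq0$ is the increment between $\lambda$ and $\lambda+1$ of the left-hand side of \eqref{lapZ}. Hence they converge weakly to
\[
(1-e^{-y})\,\frac{2h(z)}{V}\,\frac{e^{-y/\mu}}{\mu}\,\ddr y.
\]
This gives i). It also shows that
\begin{equation}\label{totalmass}
\limsup_{t\to\infty}t\,\E_z\big[1\wedge\lambda|Z_t|/t\big]\leq2h(z)/V\quad\text{for all }\lambda>0.
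\end{equation}

ii) The lower bound follows from i) by letting $y\to0$. By \eqref{CB2} and Lemma \ref{lem:apriori}, $\P_w(Z_s\neq0)\leq C|w|/s$ for all $w\in E$ and $s\geq2$. For $\eta>0$ and large $t$, we therefore have
\[
\P_z(Z_{(1+\eta)t}\neq0)\leq\E_z\Big[1\wedge\frac{C|Z_t|}{\eta t}\Big].
\]
By \eqref{totalmass}, $\limsup_tt\,\P_z(Z_t\neq0)\leq(1+\eta)\,2h(z)/V$, and $\eta$ is arbitrary. Dividing i) by ii) gives the Yaglom limit.

iii) By Proposition \ref{prop:boot}, $\Psi(\infty)=\infty$. Choose $b$ with $\Psi(b)\geq1$. For $n\geq1$, the function $u_n(z):=\E_z[1-e^{-J/n^2}]$ is at most $1\wedge b|z|$, by \eqref{CB1}. By the Markov property,
\[
u_n(z)=\E_z\big[1-e^{-J_{Ln}/n^2}\big(1-u_n(Z_{Ln})\big)\big].
\]
Apply Lemma \ref{lem:riccati} with $q=1$ and the constant solution $v=\sqrt{2m_\infty/V}$. For large $n$, the expectation in that lemma and $u_n(z)$ both differ from $\E_z[1-e^{-J_{Ln}/n^2}]$ by at most
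\[
\E_z[1\wedge b|Z_{Ln}|]\leq\frac{C_b|z|}{Ln}.
\]
Letting $n\to\infty$ and then $L\to\infty$, we find $n\,u_n(z)\to vh(z)$. In other words,
\begin{equation}\label{lapJ}
\E_z[1-e^{-qJ}]\underset{q\to0}{\sim}h(z)\sqrt{2m_\infty q/V}.
\end{equation}
In particular $J<\infty$ almost surely. The left-hand side is $q\int_0^\infty e^{-qx}\P_z(J>x)\ddr x$. Karamata's Tauberian theorem and the monotone density theorem \cite[Theorems 1.7.1 and 1.7.2]{BGT} give iii).
\end{proof}

\section{Proofs of Theorem \ref{thm3} and Proposition \ref{prop:surv}}\label{sec:cond}

\subsection{Proof of Theorem \ref{thm3}}
i) By the Markov property, the conditional probabilities of the four events given $\mathcal{F}_s$ are the values at $w=Z_s$ and $j=J_s$ of
\[
1-e^{-qj}+e^{-qj}\,\E_w[1-e^{-qJ}],\qquad\P_w(J>x-j),\qquad\P_w(|Z_{t-s}|>yt),\qquad\P_w(Z_{t-s}\neq0).
\]
Divide each by the unconditional probability. By \eqref{lapJ} and Theorem \ref{thm2}, the ratio converges to $h(w)/h(z)$ for all $w\in E$ and $j\geq0$. In the first case we use that $qj=o(\sqrt q)$, and in the third the monotonicity in $y$ and the continuity of the limit. The densities of the conditioned laws on $\mathcal{F}_s$ thus converge almost surely to the probability density $h(Z_s)/h(z)$. Scheff\'e's lemma concludes.

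ii) By Lemma \ref{lem:LLN}, for $\lambda>0$,
\[
\E_z^\uparrow\big[e^{-\lambda|Z_t|/t}\big]=\frac{\E_z\big[|Z_t|e^{-\lambda|Z_t|/t}\big]}{m_\infty h(z)}+o(1).
\]
The numerator is the derivative in $\lambda$ of the left-hand side of \eqref{lapZ}, which is concave. It therefore converges to the derivative of the limit, namely $m_\infty h(z)(1+\lambda\mu)^{-2}$. This identifies the Gamma law. In particular $|Z_t|\to\infty$ in $\P_z^\uparrow$-probability, and $\P_z^\uparrow(\mathscr{S})=1$.

iii) We change the measure on the space carrying the noises, up to a fixed time. By \eqref{itoh} the density is $1+N^h/h(z)$, and it does not vanish under the new measure. By Girsanov's theorem,
\[
B^i_t-\sigma\int_0^t\sqrt{Z_s(i)}\,\frac{\partial_ih(Z_s)}{h(Z_s)}\,\ddr s,\qquad i\in\Zd,
\]
become independent Brownian motions, and $\mathcal{M}^i$ acquires the compensator
\[
\Big(1+\ind_{\{u\leq Z_{s-}(i)\}}\frac{\Delta_{i,y}h(Z_{s-})}{h(Z_{s-})}\Big)\ddr s\,\ddr u\,\pi(\ddr y).
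\]
Substituting in \eqref{SDE} gives the two additional terms. \qed

\subsection{Proof of Proposition \ref{prop:surv} and of the equality $\theta_*=\theta_c$}
For $\theta<\theta_*$, we have $\E_zJ\leq|z|\int_0^\infty|m_t|\ddr t<\infty$. At $\theta_*$, the total progeny is finite by \eqref{lapJ}. In both cases $\P_z(\mathscr{S})=0$, by \eqref{SJ}.

Now let $\theta=\theta_*+\delta$ with $\delta>0$, and choose $\varepsilon>0$ with $\Psi_0(\varepsilon)\leq\delta\varepsilon$. This is possible since $\Psi_0'(0+)=0$. We adapt an argument of Swart \cite{Sw} for the contact process, see also \cite{CS}. By \eqref{itoh} and the bound $\Delta_{i,y}h\leq y\,\partial_ih$, the drift of $e^{-\varepsilon h(Z_t)}$ is at most
\[
e^{-\varepsilon h(Z_t)}\sum_iZ_t(i)\Big[\Psi_0\big(\varepsilon\,\partial_ih(Z_t)\big)-\delta\varepsilon\,\partial_ih(Z_t)\Big].
\]
This is nonpositive, because $0\leq\partial_ih\leq1$ and $\Psi_0$ is convex. So $e^{-\varepsilon h(Z_t)}$ is a supermartingale. It tends to $1$ outside $\mathsc r{S}$, and Fatou's lemma gives $\P_z(\mathscr{S})\geq1-e^{-\varepsilon h(z)}>0$ for $z\neq0$. Hence $\theta_c=\theta_*$.

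For the upper bound, Proposition \ref{prop:boot} provides $b$ such that $\Psi_0(b)-(\theta_*+\delta)b\geq1$ for all small $\delta$. By \eqref{SJ} and \eqref{CB1}, the survival probability from $w$ is at most $f(w):=1-e^{-b|w|}$. The comparison \eqref{theta} extends to $f$ by monotone convergence. With the Markov property and Lemma \ref{lem:apriori}, it gives
\[
\P_z(\mathscr{S})\leq P_t^{\theta_*+\delta}f(z)\leq e^{\delta t}P_t^{\theta_*}f(z)\leq e^{\delta t}C_b|z|/t.
\]
It remains to take $t=1/\delta$. \qed

\end{document}
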